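\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,enumerate,a4wide}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Existence and rigidity of Taylor cones]{Existence and rigidity of Taylor cones for charged liquid drops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study axisymmetric equilibria of a conducting liquid subject to surface tension and Coulomb repulsion in three dimensions. We prove that a drop resting on a plane electrode in a uniform field can be in equilibrium with a conical tip. Such a shape arises as a limit along a connected family of smooth equilibria issuing from the flat state. We also show that the half-angle of about $49.3^\circ$ predicted by Taylor in 1964 is the only possible one: for these drops, as well as for Rayleigh's isolated charged drop, the apex is either smooth or asymptotic to Taylor's cone. No cone condition and no growth condition on the field are assumed. The main tool is a calibration for Taylor's potential, which takes the place of a monotonicity formula.
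\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with singular equilibrium shapes of an electrified liquid. In the model of Rayleigh \cite{Ray}, a conducting drop $E\subset\R^3$ with charge $Q$ has energy $P(E)+Q^2\mathcal I_2(E)$, where $P$ is the perimeter and
\[
\mathcal I_\alpha(E)=\inf_{\mu(E)=1}\iint\frac{d\mu(x)\,d\mu(y)}{|x-y|^{3-\alpha}}.
\]
Goldman, Novaga and Ruffini \cite{GNR} proved that if $\mathcal I_2$ is replaced by $\mathcal I_\alpha$ with $\alpha\le1$, then balls are the minimizers at fixed volume and small charge. The exact threshold for $\alpha=1$ is found in \cite{LuoShi}. In the physical case $\alpha=2$ there are no minimizers \cite{GNR1,MurNov}, and one has to study critical points. A central question is whether these can have the conical tips observed since the experiments of Zeleny \cite{Zel}. Finding a setting in which such tips can be analyzed rigorously is the first of the open problems listed in \cite[Section 4]{GolRuf}.

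\smallskip

Let us describe the equilibria we consider. We use cylindrical coordinates $(r,z)$ and identify $(r,z)$ with $r+iz$. A \emph{profile} is a continuous curve $\gamma=r+iz:[0,\ell]\to\mathbb C$, smooth in $(0,\ell)$, with $r(0)=0$, $z(\ell)=0$ and
\[
r>0,\qquad \gamma'=e^{-i\theta},\qquad 0<\theta<\pi\qquad\text{in }(0,\ell).
\]
The drop $E$ is the solid of revolution whose section at height $z(s)$ is the disc of radius $r(s)$. Overhangs and necks are allowed, and no regularity is required at the \emph{apex} $\gamma(0)$. Given $\beta>0$, we consider two configurations.
\begin{itemize}
\item \emph{Isolated drops.} Here $r(\ell)=0$ and $\Omega=\R^3\setminus E$. The potential $u$ is bounded and tends to $\beta$ at infinity.
\item \emph{Sessile drops.} Here $r(\ell)>0$, $\theta$ is Lipschitz near $\ell$ with $0<\theta(\ell)<\pi$, and $\Omega=\{z>0\}\setminus E$. The function $u-\beta z$ is bounded.
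\end{itemize}
In both cases $u$ is harmonic in $\Omega$ and vanishes on $\partial\Omega\cap\{r>0\}$. The drop is an \emph{equilibrium} with pressure $\lambda\in\R$ if its mean curvature satisfies
\begin{equation}\label{EL}
\theta'+\frac{\sin\theta}{r}=\lambda+|\nabla u|^2\qquad\text{in }(0,\ell).
\end{equation}
For isolated drops this is the Euler--Lagrange equation of Rayleigh's energy, with $\beta=Q\,\mathcal I_2(E)/\sqrt{4\pi}$. The sessile case describes a drop on a plane electrode, or a meniscus pinned at a circular hole in it, under a uniform field of strength $\beta$.

Taylor \cite{Tay} observed that on a cone, \eqref{EL} forces $u$ to grow like the square root of the distance to the vertex. In polar coordinates $r=\rho\sin\vartheta$, $z=\rho\cos\vartheta$, this leads to the potential
\[
U=\rho^{1/2}P_{1/2}(\cos\vartheta),
\]
where $P_{1/2}$ is the Legendre function. Its first zero is at $\vartheta_*=130.70\ldots^\circ$, so that the cone has half-angle $49.29\ldots^\circ$ and slope angle
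\begin{equation}\label{value}
\theta_*=\vartheta_*-\frac\pi2\in(40^\circ,41^\circ).
\end{equation}
We say that an equilibrium \emph{has a Taylor cone} if
\begin{equation}\label{cone}
\lim_{s\to0}\theta(s)=\theta_*\qquad\text{and}\qquad\lim_{s\to0}r(s)|\nabla u(\gamma(s))|^2=\sin\theta_*.
\end{equation}

Taylor's solution is an infinite cone, which he realized by means of electrodes shaped along the level sets of $U$. His computation leaves two questions open. Does a finite drop in an ordinary field ever have such a tip? Must a singular tip be of this form, rather than, say, a cusp or a sequence of smaller and smaller beads? Pointed equilibria have been computed numerically with the cone built into the ansatz \cite{PGB,FdlM2}, and we refer to \cite{FdlM} for the physical literature. Rigorous results include the construction of smooth non-spherical drops by local bifurcation \cite{FonFri}, restrictions on the opening of exact dielectric cones \cite{FusJul}, and the analysis of singularities when surface tension is neglected \cite{SVW}. For the evolution problem see \cite{JulLaM,HuaKar}. As far as we know, neither question has been settled. Our purpose is to answer both in the axisymmetric setting described above.

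\subsection{Main results}

Our first theorem states that Taylor cones exist.

\begin{theorem}\label{thm:exist}
For every $\Lambda\ge0$ there is a sessile equilibrium with $\lambda\ell=\Lambda$ which has a Taylor cone.
\end{theorem}

The quantity $\lambda\ell$ is scale invariant, so one may in addition prescribe either the volume, the radius of the base or the field $\beta$. At zero pressure, which is the case of a soap film spanning a hole, a singular solution is reached from the flat film.

\begin{theorem}\label{thm:branch}
There is a connected set of pairs $(\beta,\gamma)$ which contains the flat unit disc with $\beta=0$, and whose other elements are sessile equilibria with smooth apex, $\lambda=0$ and $r(\ell)=1$. Along some sequence in this set, the fields converge and the profiles converge uniformly to those of a sessile equilibrium with a Taylor cone.
\end{theorem}

Here profiles are parametrized on $[0,1]$ proportionally to arclength, and connectedness refers to the $C^1$ topology. Both theorems rest on the following rigidity result, which holds for pressures of either sign.

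\begin{theorem}\label{thm:rigid}
Every equilibrium, isolated or sessile, either is smooth at its apex or has a Taylor cone.
\end{theorem}

These statements are the counterparts of the existence of the water wave of greatest height \cite{Tol} and of the Stokes conjecture on its angle \cite{AFT,Plo}. We borrow from that theory the plan of following a global branch of smooth solutions up to a singular limit. The analysis of the singularity is however different. For water waves one can use a monotonicity formula \cite{VarWei}. In our problem area and Dirichlet energy enter with opposite signs, and the same computation gives a difference of two squares. Nor does \eqref{EL} have a comparison principle.

We work instead with the function $T$ defined by
\[
T_r=r(u_z^2-u_r^2),\qquad T_z=-2ru_ru_z,\qquad T=0\ \text{ on the axis}.
\]
It measures the vertical electrostatic force on the part of the drop above a given point. Its boundary values are the flux familiar from surfaces of constant mean curvature \cite{KKS}, and a similar function is used for water waves in \cite{KLW}. It turns out that $T>0$, so that we can form the scale invariant quantities
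\[
y=\frac u{\sqrt T},\qquad w=\frac{r(u_r+iu_z)}{\sqrt T}.
\]
For Taylor's potential, $w$ is a function $W(y)$ of $y$. We compare a general solution with Taylor's at equal values of $y$, in the spirit of the pseudo-radial functions of \cite{BorMaz}. The heart of the paper is Proposition \ref{prop:cal}, which states that the vector field
\begin{equation}\label{introZ}
Z=\frac{e^{i\theta_*}}r\,\big(w-W(y)\big)^2\qquad\text{satisfies}\qquad
\Div Z\ge c\,\frac{|w-W(y)|^2+|w-W(y)|^4}{r^2}.
\end{equation}
This inequality uses only that $u$ is harmonic. Equation \eqref{EL} enters through the flux of $Z$ across the free surface, which is a total derivative up to terms involving the pressure. Since $|Z|^2\le C\Div Z$, we can localize \eqref{introZ} with conformally invariant cut-off functions, and no information on the shape of the tip is needed. We find that $T/r$ cannot decrease by more than a fixed factor as one moves away from the apex. If $T/r$ is small near the apex, the drop is flat there and hence smooth. Otherwise the right-hand side of \eqref{introZ} is integrable near the apex, and \eqref{cone} follows.

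We make no claim about stability. The existence of an \emph{isolated} drop with Taylor cones, which is suggested by the computations in \cite{FdlM2}, also remains open.

\medskip

Section \ref{sec:not} fixes the notation and introduces $T$. Inequality \eqref{introZ} is proven in Section \ref{sec:cal} and turned into a priori estimates in Section \ref{sec:est}. Theorem \ref{thm:rigid} is proven in Section \ref{sec:rigid}, and Theorems \ref{thm:exist} and \ref{thm:branch} in Section \ref{sec:exist}.

\section{Notation and preliminaries}\label{sec:not}

We write $A\les B$ for $A\le CB$, and $A\sim B$ for $A\les B\les A$. The dependence of the constants is specified in each section. We set $\lambda^-=\max(-\lambda,0)$.

Let $D\subset\{r>0\}$ be the meridian section of $\Omega$. Plane vectors are treated as complex numbers. The symbols $\nabla=\partial_r+i\partial_z$, $\Div$ and $\Delta$ denote the \emph{planar} operators, and integrals over $D$ are taken with respect to $dr\,dz$. Thus $\Delta u=-u_r/r$ in $D$.

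We call $\gamma((0,\ell))$ the \emph{free surface}. For a sessile drop we call $\gamma(\ell)$ the \emph{rim}, and we continue $\gamma$ along the electrode by setting $\theta=0$ for $s>\ell$. The curve $\gamma$, so continued, is denoted by $\Gamma$, and a prime denotes the derivative along it. The normal $\nu=ie^{-i\theta}$ points into $D$. On $\Gamma$ we have $\nabla u=g\nu$, where $g>0$ away from the axis and the rim by Hopf's lemma. Since $z$ is monotone along $\Gamma$,
\begin{equation}\label{right}
\ov D+t\subset\ov D\qquad\text{for all }t>0.
\end{equation}
By the maximum principle $u>0$ in $\Omega$, and in the sessile case
\begin{equation}\label{ubound}
\beta(z-z(0))\le u\le\beta z .
\end{equation}
Equation \eqref{EL} is invariant under the scaling $(\gamma,u,\lambda)\mapsto(k\gamma,\sqrt k\,u(\cdot/k),\lambda/k)$.

\subsection{Harmonic functions in Lipschitz domains}

Let $x\in\partial\Omega$ and assume that in the ball $B_R(x)\subset\R^3$ the set $\Omega$ is the region above an $L$-Lipschitz graph. Let $x_\varrho$ be the point at height $\varrho$ above $x$ in the coordinates of the graph. Then there are $p>2$ and $c>0$ such that for $\varrho\le cR$,
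\begin{equation}\label{Dahl}
\sup_{\Omega\cap B_\varrho(x)}u\ \sim\ u(x_\varrho)\ \sim\ \varrho\fint_{\partial\Omega\cap B_\varrho(x)}g\ \sim\ \varrho\Big(\fint_{\partial\Omega\cap B_\varrho(x)}g^p\Big)^{1/p},
\end{equation}
where all constants depend only on $L$. This combines the Carleson estimate, the boundary Harnack principle and Dahlberg's reverse H\"older inequality, see \cite{Dah,Ken}.

\begin{remark}\label{rem:rim}
If $\theta$ is H\"older continuous up to $s=\ell$, then near the rim $\Omega$ is the intersection of $\{z>0\}$ with a $C^{1,\alpha}$ domain, obtained by prolonging the profile along its tangent. Comparing $u$ with a harmonic function in each of these two domains gives $u\les \operatorname{dist}(\cdot,\partial\Omega)$. Hence $\nabla u$ is bounded near the rim, in terms of the $C^{1,\alpha}$ character of the domain and a local bound on $u$.
\end{remark}

\subsection{The force potential}

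From $\Delta u=-u_r/r$ we get
\[
(\partial_r-i\partial_z)\big(-r(\nabla u)^2\big)=-(\nabla u)^2+2u_r\nabla u=|\nabla u|^2 .
\]
The right-hand side is real, so the field $-r(\nabla u)^2$ is curl free. As $D$ is simply connected, there is a unique function $T$ which vanishes on the axis above the apex and satisfies
\begin{equation}\label{defT}
\nabla T=-r(\nabla u)^2,\qquad \Delta T=|\nabla u|^2=\frac{|\nabla T|}r .
\end{equation}
On $\Gamma$ we have $\nabla T=rg^2e^{-2i\theta}$, that is,
\begin{equation}\label{bdT}
T'=rg^2\cos\theta,\qquad\partial_\nu T=-rg^2\sin\theta .
\end{equation}

\begin{lemma}\label{lem:T}
For every equilibrium,
\begin{equation}\label{force}
T=r\sin\theta-\frac\lambda2r^2\qquad\text{on the free surface.}
\end{equation}
In $\ov D\cap\{r>0\}$ the function $T$ is positive and has no local minimum. Moreover, $u_z>0$ on the axis above the apex.
\end{lemma}

\begin{proof}
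By \eqref{EL} and \eqref{bdT}, the two sides of \eqref{force} differ by a constant. Extended by zero, $u^2$ is bounded and subharmonic in a punctured three-dimensional ball around the apex, and the puncture is removable. By the Riesz decomposition, $|\nabla u|^2/|x-\gamma(0)|$ is integrable near the apex in $\R^3$. Since $|\nabla T|=r|\nabla u|^2$, there are circles $C_k$ centered at the apex, with radii tending to zero, such that $\int_{C_k\cap D}|\nabla T|\to0$. One arc of $C_k\cap D$ joins the axis to the free surface, so the constant is zero. Every arc of $C_k\cap D$ has an endpoint on the free surface, and therefore $\sup_{C_k\cap D}|T|\to0$.

For an isolated drop the same argument applies at $\gamma(\ell)$ and shows that $T$ also vanishes on the axis below the drop. Moreover $T\to0$ at infinity, since $\nabla u=O(\rho^{-2})$. For a sessile drop, odd reflection gives $\nabla u=i\beta+O(\rho^{-3})$, and thus $T-\beta^2r^2/2\to0$ at infinity. In both cases, if $T\le 0$ at a point with $r>0$, then $T$ has a local minimum in $\ov D\cap\{r>0\}$. It is thus enough to exclude local minima.

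There is none in $D$, by \eqref{defT} and the strong maximum principle. By \eqref{bdT} there is none on the free surface, where $\partial_\nu T<0$, or on the electrode, where $T'>0$. A local minimum at the rim would therefore be strict. For small $\varrho$ and a suitable $k$, the function $v=(k-T)_+$ would then be nontrivial in $D\cap B_\varrho(\gamma(\ell))$ and zero on $\partial B_\varrho(\gamma(\ell))$. Integrating over this set,
\[
\int|\nabla v|^2=\int v\Delta T+\int_\Gamma v\,\partial_\nu T\le\int\frac{v|\nabla v|}r\le C\varrho\int|\nabla v|^2,
\]
where the last step is Poincar\'e's inequality on horizontal segments, see \eqref{right}. This is impossible for small $\varrho$.

Finally, for $h>z(0)$ the function $u(r,2h-z)-u(r,z)$ is positive in $\Omega\cap\{z<h\}$ by the maximum principle. Hopf's lemma gives $u_z>0$ on $\{z=h\}$.
\end{proof}

\section{A calibration for Taylor's potential}\label{sec:cal}

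In this section all constants are universal. Let $u$ be an axisymmetric harmonic function and let $T>0$ satisfy \eqref{defT}. We set
\[
y=\frac u{\sqrt T},\qquad w=\frac{r\nabla u}{\sqrt T},\qquad \mathcal D=r(\partial_r-i\partial_z),
\]
so that $r\Div X=\re\mathcal DX$ for every vector field $X$. We have $\mathcal Dr=r$, $\mathcal Du=\sqrt T\,\ov w$, $\mathcal D\nabla u=-u_r$ and $\mathcal DT=-T\ov w^2$. Hence
\begin{equation}\label{system}
2\mathcal Dy=2\ov w+y\ov w^2,\qquad 2\mathcal Dw=w-\ov w+w\ov w^2 .
\end{equation}

\subsection{Taylor's potential in the variables $y$ and $w$}

The function $L(\vartheta)=P_{1/2}(\cos\vartheta)$ solves $(L'\sin\vartheta)'=-\frac34L\sin\vartheta$ with $L(0)=1$. In particular $L'<0$ on $(0,\vartheta_*]$. On this interval we define
\[
\varphi=\arg\Big(\frac L2-iL'\Big)\in\Big(0,\frac\pi2\Big],\qquad\Theta=\vartheta-\varphi,\qquad\psi=\varphi-\Theta,\qquad n=\frac{\sin\vartheta}{\sin\psi},\qquad q=\frac{\cos\varphi}{\cos\Theta}.
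\]
Then $\nabla U=i|\nabla U|e^{-i\Theta}$ and $U=2\rho|\nabla U|\cos\varphi$. The equation for $L$ gives $\varphi=\frac34\vartheta+O(\vartheta^3)$ and $\varphi'=1-\frac{\sin(2\varphi-\vartheta)}{2\sin\vartheta}$, that is,
\begin{equation}\label{ode}
\psi'=1-\frac{\sin\psi}{\sin\vartheta},\qquad\Theta'=\frac{\sin\psi}{2\sin\vartheta}.
\end{equation}

\begin{lemma}\label{lem:ode}
On $(0,\vartheta_*]$ we have $0<\Theta\le\theta_*$, $0<\psi\le\frac\pi2-\theta_*$ and
\[
0\le q\le2\cos\psi-1,\qquad 1+q\le n\le1+\frac q{\cos\psi}\le2 .
\]
\end{lemma}

\begin{proof}
Near zero $\psi=\vartheta/2+O(\vartheta^3)$, and $\psi'=1$ at any later zero of $\psi$. Hence $\psi>0$. Since $\varphi\le\pi/2$ we also have $\psi\le\pi-\vartheta$. Thus $\Theta$ increases from $0$ to $\Theta(\vartheta_*)=\theta_*$. Wherever $\psi\ge\vartheta/2$ we have $\sin\psi\ge\sin(\vartheta/2)>\frac12\sin\vartheta$, and so $\psi'<\frac12$. It follows that $\psi\le\vartheta/2$, that is, $\psi\le2\Theta<\pi/2$. Therefore
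\[
0\le q=\cos\psi-\sin\psi\tan\Theta\le\cos\psi-\sin\psi\tan\frac\psi2=2\cos\psi-1 .
\]
From $\sin\vartheta-\sin\psi=2\cos\varphi\sin\Theta$ we get
\begin{equation}\label{n}
n=1+q\,\frac{\sin2\Theta}{\sin\psi}\ge1+q .
\end{equation}
In particular $\psi'\ge0$, and $\psi\le\psi(\vartheta_*)=\frac\pi2-\theta_*$.

By \eqref{n}, it remains to prove that $h=\tan\psi-\sin2\Theta$ is nonnegative. We have $h(0)=0$. Wherever $h\le0$ we have $n=\cos2\Theta+\sin2\Theta\cot\psi\ge\cos2\Theta+1$, and then \eqref{ode} gives
\[
nh'=\frac{n-1}{\cos^2\psi}-\cos2\Theta>0 .\qedhere
\]
\end{proof}

The force potential $T_U$ of $U$ is homogeneous of degree one. By Euler's identity, $T_U=\rho r|\nabla U|^2\sin\psi>0$. For $u=U$ we thus find
\begin{equation}\label{TaylorW}
w=i\sqrt n\,e^{-i\Theta},\qquad y=\frac{2\cos\varphi}{\sqrt{\sin\vartheta\sin\psi}},
\end{equation}
and consequently
\begin{equation}\label{yW}
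\frac y2\ov w=-i\,\frac{\cos\varphi}{\sin\psi}\,e^{i\Theta},\qquad 1+\frac y2\ov w=-i\,\frac{\cos\Theta}{\sin\psi}\,e^{i\varphi},\qquad |w|^2=1+y\re w .
\end{equation}
By \eqref{system} and \eqref{yW}, $\mathcal Dy\ne0$. Hence $\vartheta\mapsto y$ is a diffeomorphism of $(0,\vartheta_*]$ onto $[0,\infty)$, and \eqref{TaylorW} defines a smooth function $w=W(y)$ with
\begin{equation}\label{Wends}
W(0)=ie^{-i\theta_*},\qquad W(y)=i\sqrt2+O(1/y)\quad\text{as }y\to\infty .
\end{equation}
From now on we regard $\Theta,\psi,n,q$ as functions of $y\ge0$.

\subsection{The divergence inequality}

\begin{proposition}\label{prop:cal}
Let $u\ge0$ be an axisymmetric harmonic function and let $T>0$ satisfy \eqref{defT}. Set $\omega=w-W(y)$ and $Z=e^{i\theta_*}\omega^2/r$. Then
\begin{equation}\label{cal}
\Div Z\ges\frac{|\omega|^2+|\omega|^4}{r^2}.
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1:} A formula for the divergence. By \eqref{system},
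\[
2\mathcal D\omega=\omega(1+\ov w^2)+\Pi(\ov w),\qquad\text{where}\quad \Pi(X)=W-X+WX^2-W'(y)(2X+yX^2).
\]
For Taylor's potential $\omega\equiv0$, so that $\Pi(\ov W)=0$ for every $y$. As $\Pi(0)=W$, we can write
\[
\Pi(X)=\frac{(X-\ov W)(BX-W)}{\ov W}
\]
for some $B=B(y)$. Evaluating at $X=-2/y$ and using the last identity in \eqref{yW}, we get $B(1+\frac y2\ov W)=1+y\ov W$. The first two identities then give
\[
B=1+qe^{-i\psi},
\]
which holds also at $y=0$ by continuity. Set $\xi=\omega/W$ and $a=\xi\ov w/\ov W=\xi+|\xi|^2$. Since $|W|^2=n$ and $W/\ov W=-e^{-2i\Theta}$,
\[
r\mathcal D\Big(\frac{\omega^2}r\Big)=2\omega\mathcal D\omega-\omega^2=\omega^2\ov w^2+|\omega|^2\,\frac{B\ov w-W}{\ov W}
=n\big(na^2+Ba\ov\xi+e^{-2i\Theta}|\xi|^2\big).
\]
Therefore $r^2\Div Z=nF/\cos\theta_*$, where
\[
F=\cos\theta_*\re\Big[e^{i\theta_*}\big(na^2+Ba\ov\xi+e^{-2i\Theta}|\xi|^2\big)\Big].
\]

{\bf Step 2:} Reduction to a $2\times2$ matrix. Since $\im a=\im\xi$, there are real numbers $x_0,x_1,x_2$ with
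\[
\xi=x_1+ix_2,\qquad a=\frac{x_0+ie^{-i\theta_*}x_2}{\cos\theta_*}.
\]
The quantity $|\xi|^2=\re(a-\xi)$ is linear in $(x_0,x_1,x_2)$, and $1\le n\le2$. Hence \eqref{cal} follows once we show that $F\ges x_0^2+x_1^2+x_2^2$. Write $B=b-i\mu$, with $b=1+q\cos\psi$ and $\mu=q\sin\psi$, and set
\[
\chi=\theta_*-\arctan\frac\mu b,\qquad m=\frac{|B|^2}{4n},\qquad\kappa=n-b,\qquad \hat x=x_1\cos\chi+x_2\sin\chi .
\]
Expanding $F$, and using $\cos(\theta_*-2\Theta)\ge\cos\theta_*$, we find
\begin{align*}
F&=n(x_0^2-x_2^2)+|B|x_0\hat x+x_2(bx_2+\mu x_1)+\cos\theta_*\cos(\theta_*-2\Theta)(x_1^2+x_2^2)\\
&\ge n\Big(x_0+\frac{|B|}{2n}\hat x\Big)^2+\cos^2\theta_*\,(x_1^2+x_2^2)-\big(m\hat x^2-\mu x_1x_2+\kappa x_2^2\big).
\end{align*}
Let $M$ be the symmetric matrix of the quadratic form in the last bracket. All coefficients are bounded, so it suffices to prove that $\cos^2\theta_*\,\mathrm{Id}-M$ is positive definite, uniformly in $y$. We have
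\begin{equation}\label{trdet}
M_{11}\le m,\qquad\operatorname{tr}M=m+\kappa,\qquad\det M=m\kappa\cos^2\chi+\frac\mu4\,(2m\sin2\chi-\mu).
\end{equation}

{\bf Step 3:} Positivity. Let $\tau=\cos\psi\in[\frac12,1]$. By Lemma \ref{lem:ode} and $|B|\le1+q\le n$,
\begin{equation}\label{mk}
m\le\frac{1+q}4\le\frac\tau2,\qquad0\le\kappa\le q\Big(\frac1\tau-\tau\Big)=\mu\tan\psi,\qquad q\le 2\tau-1 .
\end{equation}
In particular $M_{11}\le\frac12<\cos^2\theta_*$, and only the determinant remains to be estimated.

We first check that $\mu\le b/4$, that is, $q(4\sin\psi-\tau)\le1$. We may assume that $4\sin\psi>\tau$. The inequality between arithmetic and geometric means then gives
\[
12\,q(4\sin\psi-\tau)\le\big(3(2\tau-1)+4\sin\psi-\tau\big)^2\le(\sqrt{41}-3)^2<12 .
\]
By \eqref{value} it follows that $25^\circ<\chi\le\theta_*$. Since $\psi<50^\circ$, it also follows that $n\le b+\mu\tan\psi\le1.3\,b$. Thus
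\[
2m\sin2\chi\ge\frac{b^2}{2n}\sin50^\circ\ge\frac{\sin 50^\circ}{2.6}\,b\ge\frac b4\ge\mu .
\]
By \eqref{trdet} we obtain $\det M\ge m\kappa\cos^2\theta_*$, and therefore
\[
\det(\cos^2\theta_*\,\mathrm{Id}-M)\ge\cos^2\theta_*\,\big[(1-m)(1-\kappa)-\sin^2\theta_*\big].
\]
Finally, \eqref{mk} yields
\[
2(1-m)(1-\kappa)\ge(2-\tau)\Big(2\tau^2-\tau-1+\frac1\tau\Big)=-2\tau^3+5\tau^2-\tau-3+\frac2\tau=:G(\tau).
\]
The function $G$ is convex on $(0,1]$, with $G(0.8)=0.876$ and $G'(0.8)=0.035$. Hence $G\ge0.865$ on $[\frac12,1]$, whereas $2\sin^2\theta_*<1-\cos82^\circ<0.861$. This concludes the proof.
\end{proof}

\subsection{The flux through the boundary}

Consider now an equilibrium. By Lemma \ref{lem:T}, Proposition \ref{prop:cal} applies in $D$. We set
\[
\sigma=\log\frac Tr .
\]

\begin{lemma}\label{lem:flux}
We have $Z=O(r)$ near every point of the axis above the apex. On $\Gamma$,
\begin{equation}\label{flux}
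-Z\cdot\nu=\sigma'\sin\theta_*-J\cos\theta_*,
\end{equation}
where $J=\theta'-\lambda+\frac\lambda2|w|^2$ on the free surface and $J=0$ on the electrode.
\end{lemma}

\begin{proof}
Near such a point of the axis, $u_z>0$, $u_r=O(r)$ and $T=\frac12u_z^2r^2+O(r^4)$. Hence $w=i\sqrt2+O(r)$ and $1/y=O(r)$. By \eqref{Wends}, $\omega=O(r)$.

On $\Gamma$ we have $y=0$ and $w=|w|\nu$, so that
\begin{equation}\label{omegabd}
\omega=i\big(|w|e^{-i\theta}-e^{-i\theta_*}\big).
\end{equation}
This gives $-Z\cdot\nu=-\re(Z\ov\nu)=(|w|^2-1)\sin(\theta_*-\theta)/r$. By \eqref{bdT}, $\sigma'=(|w|^2-1)\cos\theta/r$. Thus \eqref{flux} holds with $J=(|w|^2-1)\sin\theta/r$, which vanishes on the electrode. On the free surface, \eqref{force} gives
\begin{equation}\label{gw}
g^2=|w|^2\Big(\frac{\sin\theta}r-\frac\lambda2\Big),
\end{equation}
and the expression for $J$ follows from \eqref{EL}.
\end{proof}

\section{A priori estimates near the apex}\label{sec:est}

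Since nothing is known yet about the shape of the tip, we measure scales conformally. The set $D$ is a Jordan domain of the Riemann sphere. Let $f$ be a conformal map of the strip $\R\times(0,1)$ onto $D$ which sends $-\infty$ to the apex and $+\infty$ to infinity. It extends to a homeomorphism of the closures, mapping the upper side onto the axis above the apex. We define the increasing function $s(t)$ by $f(t)=\gamma(s(t))$, as long as $f(t)\in\Gamma$.

We fix $\Lambda\ge0$ and $t_*\in(-\infty,+\infty]$, and consider an equilibrium which satisfies one of the following global and local assumptions:
\begin{itemize}
\item[(G)] the drop is sessile, $0\le\lambda\ell\le\Lambda$ and $t_*=+\infty$;
\item[(L)] $s(t_*)<\ell$ and $|\lambda|s(t_*)\le1$.
\end{itemize}
In this section constants depend only on $\Lambda$, and $j,k$ denote integers not exceeding $t_*-5$.

We shall apply the divergence theorem to fields $\eta^2X$, where $\eta\in H^1(D)\cap C(\ov D)$ has compact support away from the apex. On this support $D$ is locally Lipschitz, and $X$ and $\Div X$ are bounded (recall Remark \ref{rem:rim} and Lemma \ref{lem:flux}), so that this is legitimate.

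\subsection{A Harnack inequality for the force}

On the part $s<s(t_*)$ of the free surface, let $\Phi$ be the truncation of $\theta$ to the interval $[\theta_0,\pi-\theta_0]$, where $\theta_0=\arcsin(\lambda^-r/2)\le\pi/6$. If $\lambda\ge0$, then simply $\Phi=\theta$.

\begin{lemma}\label{lem:Cacc}
If $\eta\in H^1(D)\cap C(\ov D)$ has compact support in $f((-\infty,t_*)\times[0,1))$, then
\begin{equation}\label{Cacc}
\frac16\int_D\eta^2\,\frac{1+|w|^4}{r^2}+\int_0^\ell\eta^2\big(\Phi'-2|\lambda|\big)\,ds\le30\int_D|\nabla\eta|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y=\nabla\log(rT^2)=(1-2w^2)/r$. By \eqref{defT} and \eqref{bdT},
\[
-\Div Y=\frac{1-2|w|^2+2|w|^4}{r^2}\ge\frac{1+|w|^4}{3r^2},\qquad|Y|^2\le5\,\frac{1+|w|^4}{r^2},\qquad-Y\cdot\nu=(2|w|^2-1)\frac{\sin\theta}r .
\]
The divergence theorem gives
\[
-\int_D\eta^2\Div Y-\int_\Gamma\eta^2\,Y\cdot\nu=2\int_D\eta\nabla\eta\cdot Y\le\frac1{30}\int_D\eta^2|Y|^2+30\int_D|\nabla\eta|^2 .
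\]
Since $Y\cdot\nu=0$ on the electrode, it suffices to show that $-Y\cdot\nu\ge\Phi'-2|\lambda|$ a.e.\ on the free surface. Where $\sin\theta>\lambda^-r/2$, we have $\Phi=\theta$, and \eqref{gw} gives $g^2\le2|w|^2\sin\theta/r$. Hence $-Y\cdot\nu\ge g^2-\sin\theta/r=\theta'-\lambda$. Elsewhere, $-Y\cdot\nu\ge-|\lambda|/2$ and $|\Phi'|=|\theta_0'|\le|\lambda|$ a.e.
\end{proof}

\begin{lemma}\label{lem:Har}
There are $t_j\in(j,j+1)$ and $h_j\in(\frac14,\frac12)$ with the following properties. Let $s_j,r_j,T_j,\sigma_j$ be the values of $s,r,T,\sigma$ at $f(t_j)$. Let $D_j=f([t_j,t_{j+1}]\times[0,h_j])$ and $\Gamma_j=f([t_j,t_{j+1}])$, and let $\Sigma_j$ be the image of the other three sides of the rectangle. Then:
\begin{enumerate}[(i)]
\item $r\sim r_j$ and $T\sim T_j$ on $\Sigma_j$, and in particular $|\sigma_{j+1}-\sigma_j|\les1$;
\item $\int_j^{j+1}|\sigma(f(t))-\sigma_j|\,dt\les1$;
\item $r\les r_j$ and $T\ges T_j$ in $D_j$;
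\item $r_j\le s_j\le s_{j+1}\les r_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\eta\circ f$ be a product of two piecewise linear cut-off functions, equal to one on $R_j=[j,j+2]\times[0,\frac12]$ and supported in $[j-1,j+3]\times[0,\frac34]$. By conformal invariance, $\int_D|\nabla\eta|^2\les1$. Moreover $|\int\eta^2\Phi'|\les1$, since $\Phi$ is bounded and $\eta^2$ has total variation $2$ along $\Gamma$. Thus \eqref{Cacc} gives
\begin{equation}\label{energy}
\int_D\eta^2\big(|\nabla\log r|^2+|\nabla\log T|^2\big)=\int_D\eta^2\,\frac{1+|w|^4}{r^2}\les1 .
\end{equation}
So $\log r\circ f$ and $\log T\circ f$ have bounded Dirichlet energy on $R_j$. By Fubini's theorem we can choose $t_j$ and $h_j$ such that both functions have bounded oscillation on $\{t_j\}\times[0,\frac12]$ and on $[j,j+2]\times\{h_j\}$. This proves (i). Integrating along vertical segments up to height $h_j$ proves (ii). Away from the axis, $T$ has no local minimum in $\ov D$ by Lemma \ref{lem:T}, and $r$ has no local maximum by \eqref{right}. Hence (iii) follows from (i).

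We turn to (iv). The divergence theorem for the horizontal field $\eta^2/r$, together with \eqref{energy}, gives $\int_{\Gamma_j}\sin\theta/r\les1$. By \eqref{EL} we have $\theta'\ge-|\lambda|-\sin\theta/r$. As $\theta$ is bounded, its total variation on $\Gamma_j$ is $\les1$. We now integrate the identity
\[
1=(r\cos\theta)'+r\theta'\sin\theta+r\,\frac{\sin^2\theta}r
\]
over the parts of $\Gamma_j$ lying on the free surface and on the electrode. By (iii) we obtain $s_{j+1}-s_j\les r_j$.

To sum these bounds, extend $f$ by reflection to a conformal map of $\R\times(0,2)$. The distance from $f(t+i)$ to the boundary of the image is $d(t)=\im f(t+i)-z(0)$. By Koebe's theorem, $d'(t)=|f'(t+i)|\sim d(t)$. The function $r\circ f$ is positive and harmonic in the original strip and vanishes on its upper side. By the Harnack and Hopf estimates, $r(f(t+ih))\sim|f'(t+i)|$ for $\frac14\le h\le\frac12$. Hence $r_j\sim d(t_j)$, and $r_k\les e^{-c(j-k)}r_j$ for $k\le j$. It follows that $s_{j+1}\les\sum_{k\le j}r_k\les r_j$.
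\end{proof}

\subsection{Small force implies flatness}

Lemma \ref{lem:Har} gives no upper bound for $T$ on $\Gamma_j$. The next lemma serves as a substitute.

\begin{lemma}\label{lem:flat}
There are $K>0$ and $\delta\in(0,1)$ such that the following holds whenever $\sigma_j\le-K$, $s_j<\ell$ and $|\lambda|s_j\le\delta$.
\begin{enumerate}[(a)]
\item If $\theta(s_j)\le\pi/2$, then $\theta<\pi/6$ on $[s_j,\min(s_{j+1},\ell)]$.
\item If $s_{j+1}<\ell$ and $\theta(s_{j+1})>\pi/2$, then $\theta>5\pi/6$ on $[s_j,s_{j+1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Har}, $|\lambda|s_{j+1}\les\delta$. We take $K$ large and $\delta$ small. Then $|\lambda|r\le\frac14$ on $\Gamma_j$, and $\sin\theta=e^\sigma+\lambda r/2<\frac12$ at the endpoints of $\Gamma_j$ which lie on the free surface.

Suppose that (a) or (b) fails. We move into $\Gamma_j$ from $s_j$ in case (a), and from $s_{j+1}$ in case (b), until $\sin\theta$ first equals $\frac12$. Along the resulting arc $A$ the radius $r$ increases and $|\frac\pi2-\Phi|\ge\frac\pi3$. At the first point of $A$ we have $T\le T_-:=\max_{\Sigma_j}T$. At the last point, \eqref{force} gives $T\ge T_+:=\frac14\min(r_j,r_{j+1})$. By Lemma \ref{lem:Har}(i), $\log(T_+/T_-)\ge K-C$.

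We use in \eqref{Cacc} the function
\[
\eta=\min\Big\{1,\frac{\log_+(T/T_-)}{\log(T_+/T_-)}\Big\}\ \text{ in }D_j,\qquad\eta=0\ \text{ outside }D_j .
\]
By \eqref{energy}, $\int_D|\nabla\eta|^2\les(K-C)^{-2}$. The function $\eta$ vanishes at the endpoints of $\Gamma_j$. It also vanishes on the electrode and at the rim, because $T$ increases along the electrode. By \eqref{bdT}, $T'$ has the sign of $\frac\pi2-\Phi$, so that $(\frac\pi2-\Phi)(\eta^2)'\ge0$. Therefore
\[
\int_0^\ell\eta^2\Phi'=\int_0^\ell\Big(\frac\pi2-\Phi\Big)(\eta^2)'\ge\frac\pi3\int_A|(\eta^2)'|\ge\frac\pi3 .
\]
Now \eqref{Cacc} gives $1\les\delta+(K-C)^{-2}$, which is false for $K$ large and $\delta$ small.
\end{proof}

\subsection{Propagation of non-degeneracy}

We now use the calibration. For $j<k$ let
\[
\mathcal E_{j,k}=\int_{f((j+1,k)\times(0,1))}\frac{|\omega|^2}{r^2}.
\]

\begin{proposition}\label{prop:prop}
After reducing $\delta$ if necessary, the following holds. Assume either {\rm(G)}, or {\rm(L)} with $|\lambda|s(t_*)\le\delta$. If $\sigma_j>-K$, then
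\begin{equation}\label{nondeg}
T\ges s\qquad\text{on }\Gamma_k,\text{ for every }k\ge j .
\end{equation}
In case {\rm(L)} we also have $\mathcal E_{j,k}\les1$ for every $k>j$.
\end{proposition}

\begin{proof}
Let $k>j$. Let $\eta\circ f$ be the function of $t$ alone which equals one on $[j+1,k]$, vanishes outside $[j,k+1]$ and is affine in between. By Lemma \ref{lem:flux} the axis does not contribute to the divergence theorem, and
\[
\int_D\eta^2\Div Z=-2\int_D\eta\nabla\eta\cdot Z+\sin\theta_*\int_\Gamma\eta^2\sigma'-\cos\theta_*\int_\Gamma\eta^2J .
\]
By \eqref{cal} we have $|Z|^2\les\Div Z$. Since $\int_D|\nabla\eta|^2=2$, the first term on the right is at most $\frac12\int_D\eta^2\Div Z+C$. Integrating by parts and using Lemma \ref{lem:Har}(ii), we find $\int_\Gamma\eta^2\sigma'=\sigma_k-\sigma_j+O(1)$. In the same way, $\int_0^\ell\eta^2(\theta'-\lambda)=O(1)$. Using \eqref{cal} once more, we obtain
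\begin{equation}\label{mono}
c\,\mathcal E_{j,k}+\sigma_j-\sigma_k\le C_0+C_0\,\lambda^-\int_{s(j)}^{s(k+1)}|w|^2\,ds .
\end{equation}

We claim that the last term is at most $C_0$, so that $\sigma_k\ge-K-2C_0$, for every $k>j$. In case (G) this term is zero. In case (L) we argue by induction on $k$, assuming that $\sigma_j,\dots,\sigma_{k-1}\ge-K-2C_0$. By Lemma \ref{lem:Har}(i) and (iii), $\sigma\ge-C$ on $\Gamma_{j-1}\cup\dots\cup\Gamma_k$. Hence $|w|^2=e^{-\sigma}rg^2\les rg^2$ on the interval of integration. By \eqref{EL} and an integration by parts,
\[
\int_0^{s(t_*)}rg^2\,ds=\int_0^{s(t_*)}\big(r\theta'+\sin\theta-\lambda r\big)\,ds\les s(t_*).
\]
The last term in \eqref{mono} is therefore $\les\delta$, with a constant independent of $k$. This proves the claim if $\delta$ is small.

By Lemma \ref{lem:Har}(iii) and (iv) we conclude that $T\ges T_k\ges r_k\ges s$ on $\Gamma_k$. In case (L), \eqref{force} gives $\sigma_k\le\log2$, and the bound on $\mathcal E_{j,k}$ follows from \eqref{mono}.
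\end{proof}

\section{Rigidity of the Taylor angle}\label{sec:rigid}

We first prove two regularity results for equilibria which satisfy, for some $c_0>0$ and $s_0\le\ell$,
\begin{equation}\label{Lip}
\theta\le\pi-c_0\quad\text{and}\quad r\ge c_0s\quad\text{on }(0,s_0],\qquad|\lambda|s_0\le1/c_0 .
\end{equation}
We say that \eqref{Lip} holds \emph{globally} if the drop is sessile and $s_0=\ell$.

\begin{lemma}\label{lem:reg}
Assume \eqref{Lip}. There are $c,C,\alpha>0$, depending only on $c_0$, such that for all sufficiently small $s$,
\[
|\nabla u|\le Cs^{-1/2}\quad\text{and}\quad[\nabla u]_{C^{0,\alpha}}\le Cs^{-1/2-\alpha}\qquad\text{in }D\cap B_{cs}(\gamma(s)).
\]
If \eqref{Lip} holds globally, the first bound is valid for all $s\in(0,\ell]$.
\end{lemma}

\begin{proof}
The arc $\gamma([0,s_0])$ is a Lipschitz graph over the line of direction $e^{-i(\pi-c_0)/2}$. In the global case the same is true of the whole of $\Gamma$. Otherwise, the rest of $\Gamma$ is at positive distance from the apex. Since $r(s)\ge c_0s$, for the values of $s$ in the statement $\Omega$ is the region above a Lipschitz graph in a ball of radius $\sim s$ around $\gamma(s)$, with constants depending only on $c_0$.

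By scaling we may assume that $s=1$. Integrating \eqref{EL} gives $\int_{1/2}^1g^2\les1$. We apply \eqref{Dahl} first on a small ball centered at $\gamma(1-c)$ which does not meet the electrode, and then, after Harnack's inequality, on a ball centered at $\gamma(1)$. This bounds $u$ in $L^\infty$ and $g$ in $L^p$ near $\gamma(1)$, for some $p>2$. By \eqref{EL}, $\theta'$ is bounded in $L^{p/2}$, so that $\theta$ is bounded in $C^{0,\alpha}$ on the free surface near $s=1$. We conclude by the boundary Schauder estimates or, close to the rim, by Remark \ref{rem:rim}.
\end{proof}

\begin{lemma}\label{lem:smooth}
If $\theta\le\pi/6$ on some interval $(0,\bar s]$, then $\partial E$ is smooth at the apex. If in addition $\ell=1$ and \eqref{Lip} holds globally, then $\|\theta'\|_{L^\infty(0,1)}$ is bounded in terms of $c_0$, a lower bound for $\bar s$ and an upper bound for $\beta$.
\end{lemma}

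\begin{proof}
Use polar coordinates centered at the apex. In a small ball, whose radius can be taken equal to $c_0\bar s$ in the global case, $\Omega$ is contained in the cone $\{\vartheta\le2\pi/3\}$. Since $\vartheta_*>2\pi/3$, there is $\mu\in(\frac12,1)$ such that $P_\mu(\cos\vartheta)>0$ on $[0,2\pi/3]$. The maximum principle gives $u\le C\rho^\mu$ near the apex.

Choose the exponent $p>2$ in \eqref{Dahl} so close to $2$ that $(1-\mu)p<1$. For small $s$ we have $\fint_{s/2}^sg^p\le Cs^{(\mu-1)p}$, and thus $g\in L^p(ds)$ near $s=0$. By \eqref{bdT} and \eqref{force},
\[
\frac{\sin\theta}r\le|\lambda|+\frac2s\int_0^sg^2 .
\]
By Hardy's inequality and \eqref{EL}, both $\theta/s$ and $\theta'$ belong to $L^{p/2}$ near zero. Hence $\theta$ is H\"older continuous with $\theta(0)=0$, and $\partial E$ is $C^{1,\alpha}$ at the apex. Then $g$ is H\"older continuous and $\theta'$ is bounded. Smoothness follows by applying Schauder estimates alternately to the mean curvature equation and to $u$. In the global case all these bounds are quantitative thanks to \eqref{ubound}, and Lemma \ref{lem:reg} bounds $\theta'$ away from the apex.
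\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Choose $t_*$ so negative that (L) holds with $|\lambda|s(t_*)\le\delta$. We distinguish two cases.

{\bf Case 1:} There is $j_0$ such that $\sigma_j\le-K$ for all $j\le j_0$. Suppose that $\theta(s_j)>\pi/2$ for some $j\le j_0$. Repeated use of Lemma \ref{lem:flat}(b) then gives $r'=\cos\theta<0$ on $(0,s_j)$, which is impossible since $r(0)=0$. Thus Lemma \ref{lem:flat}(a) applies for every $j\le j_0$, and $\theta<\pi/6$ near the apex. By Lemma \ref{lem:smooth} the apex is smooth.

{\bf Case 2:} We have $\sigma_j>-K$ along a sequence $j\to-\infty$. Proposition \ref{prop:prop} shows that $T\ges s$ for all small $s$, and that
\begin{equation}\label{finite}
\int_{D\cap B_\varrho(\gamma(0))}\frac{|\omega|^2}{r^2}<\infty\qquad\text{for some }\varrho>0 .
\end{equation}
By \eqref{force} we have $r\sin\theta\ges s$ for small $s$, so that \eqref{Lip} holds for some $s_0$. By Lemma \ref{lem:reg}, $|\nabla T|\les1$ in $A_s=D\cap B_{cs}(\gamma(s))$. After reducing $c$, we thus have $T\sim r\sim s$ in $A_s$. Using Lemma \ref{lem:reg} again, we see that $y$, $w$ and $\omega$ are bounded in $A_s$, with H\"older seminorms $\les s^{-\alpha}$.

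By \eqref{finite}, $s^{-2}\int_{A_s}|\omega|^2\to0$ as $s\to0$. Since $D$ is uniformly Lipschitz at $\gamma(s)$, the H\"older bound implies that $\omega(\gamma(s))\to0$. In view of \eqref{omegabd}, this means that $\theta\to\theta_*$ and $|w|\to1$. Finally, $rg^2\to\sin\theta_*$ by \eqref{gw}.
\end{proof}

\section{Existence of drops with a Taylor cone}\label{sec:exist}

We fix $\Lambda\ge0$ and use the scale invariance to normalize $\ell=1$. Constants depend only on $\Lambda$.

\subsection{A global continuum of smooth equilibria}

Let $X=\{\theta\in C^{0,1/2}([0,1]):\theta(0)=0\}$ and $r_\theta(s)=\int_0^s\cos\theta$. We work in the open set
\[
\mathcal O=\{\theta\in X\ :\ |\theta|<\pi\text{ on }[0,1],\ r_\theta>0\text{ on }(0,1]\}.
\]
To $\theta\in\mathcal O$ we associate the curve $\gamma_\theta$ with $\gamma_\theta'=e^{-i|\theta|}$ which starts on the axis and ends on $\{z=0\}$. Continued along the electrode, it is a Lipschitz graph in the meridian plane. It thus bounds an axisymmetric domain $\Omega_\theta\subset\{z>0\}$, which is $C^{1,1/2}$ away from the rim. Let $v_\theta$ be the harmonic function in $\Omega_\theta$ with zero boundary values and $v_\theta-z$ bounded, and let $g_\theta=|\nabla v_\theta|\circ\gamma_\theta$.

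We have $z-1\le v_\theta\le z$. By Schauder estimates and Remark \ref{rem:rim}, $\|g_\theta\|_{L^\infty}$ is locally bounded on $\mathcal O$. By the same estimates and the uniqueness of $v_\theta$, the map $\theta\mapsto g_\theta(s)$ is continuous for every $s<1$.

We let the pressure depend on the profile, in such a way that it is switched on only once a tip has begun to form. Let $\delta$ be as in Section \ref{sec:est} and set $\delta_0=\delta/(1+\Lambda)$. Let $\zeta:\R\to[0,1]$ be continuous, with $\zeta=0$ on $(-\infty,\pi/6]$ and $\zeta=1$ on $[\pi/5,\infty)$. We define
\[
\lambda(\theta)=\Lambda\,\zeta\Big(\max_{[0,\delta_0]}|\theta|\Big),\qquad
\mathcal K(\beta,\theta)(s)=\frac1s\int_0^st\Big(\lambda(\theta)+\beta^2g_\theta^2+\frac\theta t-\frac{\sin\theta}{r_\theta}\Big)dt .
\]
Near $t=0$ we have $\theta/t-\sin\theta/r_\theta=O(\|\theta\|_X^3\,t^{1/2})$. So the bracket is bounded in $L^\infty(0,1)$ locally uniformly in $(\beta,\theta)$, and it depends continuously on $(\beta,\theta)$ for every $t\in(0,1)$. Hence $\mathcal K$ is locally bounded with values in the Lipschitz functions, and $\mathcal K:[0,\infty)\times\mathcal O\to X$ is continuous and locally compact. The equation $\theta=\mathcal K(\beta,\theta)$ is equivalent to
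\begin{equation}\label{fixed}
\theta'+\frac{\sin\theta}{r_\theta}=\lambda(\theta)+\beta^2g_\theta^2 .
\end{equation}
Let $\mathcal C\subset[0,\infty)\times\mathcal O$ be the connected component of $(0,0)$ in the set of solutions.

\begin{lemma}\label{lem:cont}
The set $\mathcal C$ is not compact. Each of its elements other than $(0,0)$ is a sessile equilibrium with smooth apex, field $\beta>0$ and pressure $\lambda(\theta)\in[0,\Lambda]$.
\end{lemma}

\begin{proof}
By \eqref{fixed}, $(r\sin\theta)'=(\lambda+\beta^2g_\theta^2)\,r\cos\theta$. If $\beta>0$, then by Hopf's lemma $r\sin\theta$ is strictly increasing wherever $|\theta|<\pi/2$. Thus $\theta>0$ near $s=0$, and $\theta$ cannot return to zero. Schauder estimates show that the surface is smooth away from the rim. We therefore have a sessile equilibrium with $u=\beta v_\theta$.

If $\beta=0$, then $r\sin\theta=\lambda r^2/2$, and so $\theta=\lambda s/2$. Since $\Lambda\delta_0/2<\pi/6$, this forces $\lambda(\theta)=0$ and $\theta=0$. Near this solution $\mathcal K(0,\theta)=O(\|\theta\|_X^3)$, so its Leray--Schauder index is one.

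We conclude by the classical continuation argument, see \cite{Rab}. If $\mathcal C$ were compact, it would have a bounded, relatively open neighborhood, with closure in $[0,\infty)\times\mathcal O$ and no solution on its boundary, on which $\mathcal K$ is compact. The degree of $\mathrm{Id}-\mathcal K(\beta,\cdot)$ on the slices of this neighborhood would not depend on $\beta$. But it equals one for $\beta=0$ and zero for large $\beta$.
\end{proof}

\subsection{Uniform bounds and the singular limit}

For $(\beta,\theta)\in\mathcal C$, let $\bar s$ be the first point at which $\theta=\pi/6$. We set $\bar s=1$ if there is no such point.

\begin{lemma}\label{lem:unif}
For every $(\beta,\theta)\in\mathcal C$ with $\beta>0$, condition \eqref{Lip} holds globally, with $c_0$ depending only on $\Lambda$. Moreover,
\begin{equation}\label{unif}
\beta\les1,\qquad|\theta'|\les\frac1s\ \text{ on }(0,1),\qquad r\sin\theta-\frac\lambda2r^2\ges s\ \text{ on }(\bar s,1].
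\end{equation}
\end{lemma}

\begin{proof}
The equilibrium satisfies (G). Suppose that $\bar s<1$, and let $j$ be such that $s_j<\bar s\le s_{j+1}$. By the definition of $\lambda(\theta)$, either $\lambda=0$ or $\bar s\le\delta_0$. In both cases $\lambda s_j\le\delta$. Since $\theta(s_j)<\pi/6=\theta(\bar s)$, Lemma \ref{lem:flat}(a) shows that $\sigma_j>-K$. The last bound in \eqref{unif} now follows from \eqref{nondeg} and \eqref{force}.

As $\lambda\ge0$, this bound gives $r\ges s$ and $\sin\theta\ges1$ on $(\bar s,1]$. On $(0,\bar s]$ we have $\theta\le\pi/6$ and $r\ge s/2$. This proves \eqref{Lip}, and the bound on $\theta'$ follows from Lemma \ref{lem:reg} and \eqref{EL}.

Lemma \ref{lem:reg} also gives $u\les1$ in a disc of fixed radius around $\gamma(1/2)$. By \eqref{Lip}, the sector $\gamma(1/2)+\{0<\arg<c_0\}$ lies in $D$. Harnack's inequality along its bisector gives $u\les1$ at a point with $z=2$. Hence $\beta\les1$ by \eqref{ubound}.
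\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:exist} and \ref{thm:branch}]
The set $\mathcal C$ is closed in $[0,\infty)\times\mathcal O$. By Lemma \ref{lem:cont} it contains a sequence $(\beta_n,\theta_n)$, with $\beta_n>0$, no subsequence of which converges in $[0,\infty)\times\mathcal O$. We claim that the corresponding points $\bar s_n$ tend to zero. Otherwise, by Lemmas \ref{lem:unif} and \ref{lem:smooth}, the functions $\theta_n$ would be uniformly Lipschitz along a subsequence. A further subsequence would converge in $[0,\infty)\times X$, and the limit of $\theta_n$ would lie in $\mathcal O$ by \eqref{Lip}.

By \eqref{unif} we may assume that $\beta_n\to\beta$, $\lambda(\theta_n)\to\lambda$, and $\theta_n\to\theta$ locally uniformly in $(0,1]$, with $\theta$ locally Lipschitz in $(0,1]$. The profiles converge uniformly to a curve $\gamma$ with $\gamma'=e^{-i\theta}$, and
\begin{equation}\label{limit}
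r\sin\theta-\frac\lambda2r^2\ges s\qquad\text{on }(0,1].
\end{equation}
In particular $r>0$ and $0<\theta<\pi$ on $(0,1]$. By \eqref{ubound} and Lemma \ref{lem:reg}, a subsequence of the potentials converges to a function $u$ which is harmonic in the limit domain, vanishes on its boundary away from the apex, and has $u-\beta z$ bounded. By Schauder estimates, the normal derivatives converge locally uniformly for $s\in(0,1)$. Hence \eqref{EL} holds in the limit, and $\gamma$ is smooth in $(0,1)$.

If $\beta=0$, then $u=0$, and \eqref{EL} gives $r\sin\theta-\lambda r^2/2=0$, contradicting \eqref{limit}. Thus $\beta>0$, and the limit is a sessile equilibrium. By \eqref{limit}, $\sin\theta\ges1$, so that the apex is not smooth. By Theorem \ref{thm:rigid} the drop has a Taylor cone.

Since $\theta_*>\pi/5$, there is $s\in(0,\delta_0)$ with $\theta(s)>\pi/5$. Hence $\lambda(\theta_n)=\Lambda$ for large $n$, and $\lambda=\Lambda$. This proves Theorem \ref{thm:exist}.

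If $\Lambda=0$, every element of $\mathcal C$ has zero pressure. The function $\theta\mapsto r_\theta(1)$ is continuous and bounded below on $\mathcal C$. Dilating each element, as well as the limit, by the factor $1/r(1)$ gives Theorem \ref{thm:branch}.
\end{proof}

\end{document}
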